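\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Filter}{\textnormal{\textsf{Filter}}}

\title{Optimal Algorithms for \\ Lower Envelopes and Single Faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes the lower envelope of $n$ curves, any two of which cross at most a constant number of times, in $O(n\log h)$ time, where $h$ is the size of the envelope. This is optimal, and it removes the inverse-Ackermann-type factors from the bounds of Atallah (1985) and Hershberger (1989). The counting argument behind it also yields an optimal $O(n\log n)$ expected time algorithm for a single face in an arrangement of segments, improving on Chazelle, Edelsbrunner, Guibas, Sharir, and Snoeyink (SICOMP 1993).
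\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{lower envelope} of $n$ functions of one real variable is their pointwise minimum. To compute it is to list, from left to right, the intervals on which each function attains the minimum. This is a basic subroutine of computational geometry: convex hulls, visibility regions, and proximity questions for moving points all reduce to it~\cite{SA95}.

If any two of the functions cross at most $s$ times, then the envelope has at most $\lambda_s(n)$ pieces, where $\lambda_s(n)$ is the maximum length of a Davenport--Schinzel sequence of order $s$ on $n$ symbols. For $s\ge 3$ this is slightly superlinear. For instance, $\lambda_3(n)=\Theta(n\alpha(n))$, where $\alpha$ is the inverse-Ackermann function. The textbook algorithm, due to Atallah~\cite{Ata85}, takes $O(\lambda_s(n)\log n)$ time. The known lower bound is only $\Omega(n\log n)$, and the output has size $o(n\log n)$. This leaves the following question:

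\begin{center}
\emph{Can the lower envelope of $n$ curves with a bounded number \\ of pairwise crossings be computed in $O(n\log n)$ time?}
\end{center}

The answer was known to be yes in special cases. For $s\le 2$ the function $\lambda_s$ is linear, so Atallah's algorithm suffices. Hershberger~\cite{Her89} reached $O(n\log n)$ for line segments, although their envelope can have $\Theta(n\alpha(n))$ pieces. For cubic polynomials, circular arcs, and general curves, all previous bounds that we know of exceed $n\log n$ by an unbounded factor.

We work in the usual abstract model, where the only available operation on curves is to \emph{compare} two of them. A comparison reports, in constant time, where the two curves change order and which one is lower in between. Our main theorem answers the question for every $s$.

\begin{theorem}\label{thm:main}
Fix $s\ge1$. There is a deterministic algorithm that, given $n$ curves any two of which change order at most $s$ times, computes their lower envelope in $O(n\log(h+1))$ worst-case time, where $h$ is the number of pieces of the envelope.
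\end{theorem}

The bound is optimal in the algebraic decision tree model, even for lines~\cite{KS86}. The theorem covers partially defined functions, and hence algebraic arcs of bounded degree. Applied to support functions, it computes the convex hull of $n$ convex bodies with a bounded number of common outer tangents per pair within the same bound.

A closely related problem is to compute the face containing a given point in an arrangement of $n$ segments. It arises in translational motion planning, and it has a similar gap: the best bound that we know of is $O(n\alpha(n)\log n)$ expected time~\cite{CEGSS93}. We close this gap as well.

\begin{theorem}\label{thm:face}
There is a Las Vegas algorithm that, given $n$ segments and a point $p$ in general position, computes the face of the arrangement containing $p$ in $O(n\log n)$ expected time.
\end{theorem}

This is optimal because the problem contains sorting. Unlike Theorem~\ref{thm:main}, it uses randomness and is limited to straight segments. We do not know how to remove either restriction.

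\subsection{A brief history of the lower envelope problem}

Table~\ref{tab:history} summarizes earlier algorithms. The book of Sharir and Agarwal~\cite{SA95} gives a full account of the area.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Year} & \textbf{Algorithm} & \textbf{Input} & \textbf{Running time}\\
\midrule
1985 & Atallah~\cite{Ata85} & total functions & $O(\lambda_s(n)\log n)$\\
1986 & Kirkpatrick and Seidel~\cite{KS86} & lines & $O(n\log h)$\\
1989 & Hershberger~\cite{Her89} & partial functions & $O(\lambda_{s+1}(n)\log n)$\\
1996 & Chan~\cite{Cha96} & segments & $O(n\log h)$\\
 & Theorem~\ref{thm:main} & total or partial functions & $O(n\log h)$\\
\midrule
\multicolumn{4}{@{}l}{\emph{A single face}}\\
1990 & Edelsbrunner, Guibas, and Sharir~\cite{EGS90} & segments & $O(n\alpha(n)\log^2 n)$\\
1993 & Chazelle et al.~\cite{CEGSS93} & segments & $O(n\alpha(n)\log n)$ expected\\
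1995 & Amato, Goodrich, and Ramos~\cite{AGR95} & segments & $O(n\alpha(n)^2\log n)$\\
 & Theorem~\ref{thm:face} & segments & $O(n\log n)$ expected\\
\bottomrule
\end{tabular}
\caption{Algorithms for envelopes and single faces. Any two functions intersect at most $s$ times.}
\label{tab:history}
\end{table}

\paragraph{The size of an envelope.}
Davenport and Schinzel~\cite{DS65} observed that two functions with at most $s$ crossings cannot alternate $s+2$ times along the envelope. Szemer\'edi~\cite{Sze74} proved $\lambda_s(n)=O(n\log^*n)$. Hart and Sharir~\cite{HS86} determined $\lambda_3$, and Wiernik and Sharir~\cite{WS88} realized their lower bound with segments. The higher orders were determined through the work of Agarwal, Sharir, and Shor~\cite{ASS89}, Nivasch~\cite{Niv10}, and Pettie~\cite{Pet15}.

One ingredient of these proofs matters for us. If the sequence is cut into $M$ blocks, then the number of pairs (symbol, block containing it) is $O(n+M\log^{O(1)}M)$~\cite{ASS89,Niv10}. The superlinear behavior is therefore invisible until the blocks become very short.

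\paragraph{Computing an envelope.}
Atallah's algorithm merges envelopes as in merge sort, and pays for up to $\lambda_s(n)$ pieces on each of $\log n$ levels. Hershberger used an interval tree on the endpoints of partial functions to form groups with smaller envelopes. This lowers the order from $s+2$ to $s+1$, which is enough for segments. It relies on knowing the endpoints, and it does not help for total functions. Output-sensitive algorithms for curved objects~\cite{Cha96,NY98} also carry an inverse-Ackermann-type factor.

\paragraph{Computing a single face.}
Guibas, Sharir, and Sifrony~\cite{GSS89} analyzed the boundary of a face as a Davenport--Schinzel sequence. The fastest earlier algorithms~\cite{CEGSS93,BDS95} insert the segments in random order. They pay for about $\alpha(n)$ conflicts per segment at each of $\log n$ scales.

\paragraph{Removing inverse-Ackermann factors elsewhere.}
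For staircase Monge matrices, Chan~\cite{Cha21} used randomization to remove the factor $\alpha$ from the algorithm of Klawe and Kleitman~\cite{KK90}. For minimum spanning trees, Khanna, Putterman, and Song~\cite{KPS26} recently removed it deterministically. Like theirs, our analysis counts combinatorial states.

\subsection{Technical Overview}

\paragraph{A Parallel with Spanning Trees}
The algorithm of~\cite{KPS26} alternates a step that shrinks the instance with a deterministic \emph{filter} that discards redundant edges. The filter projects edges onto a few portals without checking that the projections are valid. It keeps a projection record and checks that record only later. Its decisions depend on a combinatorial state with few possible values, and counting these values is what replaces random sampling.

We borrow the general idea of counting states, and our envelope algorithm has a similar outline. Our filter also acts on unchecked claims, summarizes them by records drawn from a small set, and makes a comparison only when the records call for one. In our setting the pigeonhole principle can replace the union bound that~\cite{KPS26} uses to choose a schedule, so the resulting algorithm is explicit.

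\paragraph{Why Splitting Is Not Enough}
We divide the real line into slabs, each with a list of \emph{candidates}: curves that might be lowest somewhere in it. A slab can be split by pairing its curves and cutting at quantiles of their crossings, as in prune-and-search~\cite{Meg83,KS86}. This shortens the longest list by a constant factor. However, it also multiplies the total number of candidates by a constant, which cannot be repeated $\log n$ times.

By the block bound above, only $O(n)$ candidates are genuine as long as there are at most $n/\log^{O(1)}n$ slabs. We need to find the false ones in linear time, without knowing the envelope.

\paragraph{Intuition for the Filter Procedure}
We treat every candidate as if it were genuine. We take a bundle of $2^{s+1}$ slabs that list the same curve and project it onto a leaf and $s+1$ of its ancestors in a binary tree over the slabs. These nodes form the bundle's \emph{record}.

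If two curves have bundles with the same record, then they claim to alternate $s+2$ times, which is impossible. This alternation plays the role of a cycle in the spanning tree problem: one comparison identifies a candidate to discard. There are at most $n$ records, so most bundles find a partner whenever the number of candidates is a large multiple of $n$. The count itself is a constructive form of the known block bound. What is new is to run it on lists that violate the bound.

\paragraph{From Envelopes to Faces}
Following Clarkson and Shor~\cite{CS89}, we compute the face of a large random sample and trace the other segments through it. A typical segment may leave and re-enter this face about $\alpha(n)$ times, and each re-entry is found by ray shooting. We cut the outside of the face into small rooms separated by portals. A shot that stays in one room costs $O(\log\log n)$. The record count shows that a random segment needs only $O(1)$ shots that cross a portal.

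\subsection{AI Acknowledgments}
This paper, including its proofs, was written by an AI system.

\section{Preliminaries}
Logarithms are to base $2$, and hidden constants may depend on $s$. Running times are for the real RAM.

\paragraph{Curves.} We use the following abstraction.

\begin{definition}[$s$-family]
An \emph{$s$-family} is a finite set of \emph{curves}, together with a total order $<_x$ on them for each $x\in\R$. For every two curves, at most $s$ \emph{breakpoints} divide $\R$ into intervals on which their relative order is constant. Each breakpoint belongs to the interval on its right. A \emph{comparison} returns these breakpoints and the order on each interval in constant time. The \emph{lower envelope} is the list of maximal intervals on which the lowest curve is constant, each labeled with that curve.
\end{definition}

\begin{remark}
Continuous functions with at most $s$ pairwise intersections form an $s$-family, where $<_x$ is their order just to the right of $x$. If the functions are defined only on intervals, we treat undefined values as $+\infty$ and break ties by index. Two functions then change order only at their intersections and their four endpoints, so they form an $(s+4)$-family.
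\end{remark}

\begin{fact}[\cite{Ata85,Sze74}]\label{fact:slow}
The lower envelope of an $s$-family of $k\ge2$ curves can be computed deterministically in $O(\lambda_s(k)\log k)=O(k\log k\log^*k)$ time.
\end{fact}

We also use linear-time selection~\cite{BFPRT73}, and constant-time lowest common ancestor queries after linear preprocessing~\cite{HT84}.

\paragraph{Faces.} Let $S$ be a set of $n$ segments and $p$ a point on none of them. \emph{General position} means that no segment is vertical, no three meet at a point, no endpoint lies on another segment, and $p$, the endpoints, and the crossings have distinct abscissas.

Fix a box with everything in its interior. For $R\subseteq S$, let $\Phi(R)$ be the face containing $p$ in the arrangement of $R$, clipped to the box. An edge of $\Phi(R)$ is counted once for each of its sides that faces $\Phi(R)$.

\begin{fact}[\cite{GSS89}; see also {\cite[Chapter 5]{SA95}}]\label{fact:ds}
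The face $\Phi(R)$ has $O(|R|\alpha(|R|))$ edges, and each segment appears on at most one component of its boundary. List the edges of a component in boundary order. They can be labeled, using at most four symbols per segment, so that the sequence of labels has no subsequence $ababa$ with $a\ne b$.
\end{fact}

\begin{fact}[\cite{EGS90}]\label{fact:slowface}
A given face in an arrangement of $k\ge2$ segments can be computed in $O(k\alpha(k)\log^2k)$ time.
\end{fact}

\begin{fact}[\cite{HS95,Kir83}]\label{fact:shoot}
After $O(k\log k)$ preprocessing, ray shooting inside a simple polygon with $k$ vertices takes $O(\log k)$ time. The same bounds hold for point location in a planar subdivision of size $k$.
\end{fact}

\section{The Filter Procedure}

\subsection{Overview and Formal Algorithm}

Fix an $s$-family of $n\ge2$ curves. A \emph{slab} is an interval of the form $[a,b)$, where either end may be infinite. A \emph{state} consists of disjoint slabs, stored from left to right, and a list of curves for each slab. A pair $(f,\sigma)$ with $f$ on the list of $\sigma$ is a \emph{candidate}, and the \emph{load} of a slab is the length of its list. The state is \emph{valid} if every curve that is lowest at some point of a slab is on that slab's list.

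For a state with $M$ slabs, we write
\[
K=2^{s+1},\qquad \ell=\max\{1,\lceil\log M\rceil\}.
\]

\begin{lemma}[Filter Procedure]\label{lem:filter}
Consider a valid state with $M$ slabs and $m$ candidates, where $M\ell^{s+1}\le n$ and $m>4Kn$. In $O(m)$ time, one can deterministically delete at least $m/(4K)$ candidates so that the state remains valid.
\end{lemma}

The procedure is Algorithm~\ref{alg:filter}. Records are defined in the next subsection.

\begin{algorithm}[htbp]
\caption{\Filter}\label{alg:filter}
Identify the slabs, in order, with the first $M$ leaves of a complete binary tree of height $\ell$.\\
For each curve, cut the sorted list of its slabs into \emph{bundles} of exactly $K$ slabs, ignoring the fewer than $K$ that are left over.\\
Compute the record of each bundle.\\
Form as many disjoint pairs of bundles with equal records as possible.\\
\ForEach{pair of bundles, belonging to curves $f$ and $g$}{
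Compare $f$ and $g$.\\
Delete $(f,\sigma)$ for each $\sigma$ in the bundle of $f$ on all of which $g$ is below $f$.\\
Delete $(g,\sigma)$ for each $\sigma$ in the bundle of $g$ on all of which $f$ is below $g$.
}
\end{algorithm}

\subsection{Counting Records}

This subsection is purely combinatorial.

\begin{definition}[Record]
Let $A_0$ be a set of $K$ leaves. For $i=1,\dots,s+1$, let $v_i$ be the lowest common ancestor of $A_{i-1}$. Let $A_i$ be the larger of the two parts of $A_{i-1}$ that lie under the children of $v_i$, breaking ties to the left. Let $a$ be the leftmost leaf of $A_{s+1}$. The \emph{record} of $A_0$ is $(a,v_1,\dots,v_{s+1})$.
\end{definition}

By induction, $|A_i|\ge2^{s+1-i}$. Thus $|A_{i-1}|\geq 2$ at each step, and the definition makes sense.

\begin{claim}\label{clm:record}
There are at most $M\ell^{s+1}$ records. Each record determines $s+2$ pairwise disjoint intervals of leaves, and every set with that record has a leaf in each of them.
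\end{claim}
\begin{proof}
The nodes $v_1,\dots,v_{s+1}$ are distinct proper ancestors of $a$. A record is therefore specified by $a$ and $s+1$ depths in $\{0,\dots,\ell-1\}$.

Let $Z_0=\{a\}$. For $i\ge1$, let $Z_i$ be the set of leaves under the child of $v_i$ that is not on the path to $a$. These are pairwise disjoint intervals, and they depend only on the record. The leaf $a$ belongs to $A_0$. For $i\ge1$, both children of $v_i$ have a leaf of $A_{i-1}$ under them, so $Z_i$ meets $A_0$.
\end{proof}

\begin{lemma}\label{lem:pairs}
Suppose that each of $n$ objects is assigned a subset of the $M$ leaves, and that these subsets have total size $m$. Form and pair bundles as in Algorithm~\ref{alg:filter}. Then the number of pairs is at least
\[
\tfrac12\left(m/K-n-M\ell^{s+1}\right).
\]
In each pair, the bundles belong to different objects $f$ and $g$. Moreover, there are leaves $\tau_1<\dots<\tau_{s+2}$ such that $\tau_j$ is in the bundle of $f$ for odd $j$ and in the bundle of $g$ for even $j$.
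\end{lemma}
\begin{proof}
Each object has fewer than $K$ leaves left over, so there are at least $m/K-n$ bundles. At most one bundle per record stays unpaired. The bound now follows from Claim~\ref{clm:record}.

Two bundles with the same record share the leaf $a$, whereas the bundles of one object are disjoint. Hence $f\ne g$. Finally, order the intervals of Claim~\ref{clm:record} from left to right, and choose $\tau_j$ in the $j$th interval from the required bundle.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
A candidate is deleted only when another curve is below it throughout its slab. The state therefore stays valid, whether or not that other curve is listed there.

Consider a pair of bundles, and take $\tau_1,\dots,\tau_{s+2}$ from Lemma~\ref{lem:pairs}. Suppose that the pair causes no deletion. Then each odd $\tau_j$ contains a point where $f$ is below $g$, and each even $\tau_j$ contains a point where $g$ is below $f$. The slabs are disjoint and in order, so $f$ and $g$ change order at least $s+1$ times. This is a contradiction.

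Each pair thus deletes a candidate from its own two bundles, and different pairs delete different candidates. By Lemma~\ref{lem:pairs}, the number of deletions is at least $\frac12(m/K-2n)\ge m/(4K)$.

One left-to-right scan of the slabs produces the sorted list of each curve. A record takes $s+1$ ancestor queries and constant additional time. It can be encoded as an integer below $M\ell^{s+1}\le n$, so the bundles can be paired using an array of size $n$. Each pair then takes constant time. The total is $O(m+n+M)=O(m)$.
\end{proof}

\section{The Final Algorithm}

We need two more operations. The first shortens a list, and the second removes slabs that are already finished.

\begin{lemma}[Splitting]\label{lem:split}
Let $N\ge4$, and let $\sigma$ be a slab of load $k\le N$ in a valid state. In $O(k)$ time, one can replace $\sigma$ by at most $2s$ slabs, each of load at most $\min\{k,7N/8\}$, so that the state remains valid.
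\end{lemma}
\begin{proof}
Pair up the listed curves, leaving at most one unpaired, and compare each pair. Collect the multiset of breakpoints in the interior of $\sigma$. Its size $B$ is at most $sN/2$. If $B>0$, cut $\sigma$ at the breakpoints of ranks $\lceil jB/(2s)\rceil$ for $1\le j<2s$, found by selection. Each new slab has at most $B/(2s)\le N/4$ of these breakpoints in its interior.

In each new slab, keep the unpaired curve, and keep both curves of every pair that has a breakpoint in the interior of the slab. Every other pair has a fixed order on the slab, and we keep only its lower curve. This preserves validity. The load is at most $(N+1)/2+N/4\le7N/8$.
\end{proof}

To \emph{test} a slab, we find the listed curve that is lowest at its left end and compare it with all other listed curves. If it is lowest on the whole slab, we label the slab with it and \emph{retire} the slab from the state. This takes time linear in the load. In a valid state, a slab that is tested but not retired has a breakpoint of the envelope in its interior.

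\begin{algorithm}[htbp]
\caption{$\textsf{Envelope}$}\label{alg:envelope}
Start with the single slab $\R$, listing all $n$ curves.\\
$N\gets n$, \ $N_0\gets81sK\lceil\log n\rceil^{s+1}$.\\
\While{$N>N_0$}{
Split every slab of load more than $7N/8$ by Lemma~\ref{lem:split}.\\
Test every slab, and retire the finished ones.\\
\lWhile{there are more than $4Kn$ candidates}{run \Filter}
$N\gets7N/8$.
}
Apply Fact~\ref{fact:slow} to the list of each remaining slab, and clip the result to the slab.\\
\Return the concatenation of these results and the retired slabs, merging equal neighbors.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We analyze Algorithm~\ref{alg:envelope}. Call an iteration of the outer loop a \emph{round}. We claim that the following hold at the start of each round and after the last one:
\begin{enumerate}
\item The state is valid, and every load is at most $N$.
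\item There are at most $4Kn$ candidates and at most $h$ slabs.
\end{enumerate}
Both hold initially. Provided that Lemma~\ref{lem:filter} applies whenever \Filter\ is called, splitting restores the load bound, testing restores the bound of $h$ slabs, and filtering restores the candidate bound. All three steps preserve validity.

To check the hypothesis of Lemma~\ref{lem:filter}, consider a round with parameter $N$. It splits at most $4Kn/(7N/8)<5Kn/N$ slabs, and so creates fewer than $10sKn/N$ new ones. The earlier rounds had parameters $(8/7)^jN$ for $j\ge1$. Thus the number of slabs created so far, and in particular $M$, is at most
\[
1+\frac{10sKn}{N}\sum_{j\ge0}\left(\frac78\right)^j\le\frac{81sKn}{N}<\frac{n}{\lceil\log n\rceil^{s+1}}.
\]
Hence $\ell\le\lceil\log n\rceil$ and $M\ell^{s+1}\le n$, as required. The invariants follow, and so the output is correct.

For the running time, suppose a round starts with $m$ candidates. Splitting and testing take $O(m)$ time and leave at most $2sm$ candidates. Each call to \Filter\ takes linear time and removes a $1/(4K)$ fraction of them, so all calls together take $O(m)$ time. By the invariants, $m\le\min\{4Kn,hN\}$. The total over all rounds is therefore
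\[
\sum_{j\ge0}O\!\left(\min\left\{n,\ hn\,(7/8)^j\right\}\right)=O(n\log(h+1)).
\]

After the last round there are $O(\min\{n,hN_0\})$ candidates, and each load is at most $N_0$. By Fact~\ref{fact:slow}, finishing costs $O(\log N_0\log^*N_0)=O((\log\log n)^2)$ per candidate. If $h\ge\sqrt n$, the total is $O(n\log n)=O(n\log h)$. Otherwise it is $\sqrt n\log^{O(1)}n=O(n)$. Finally, we keep all $O(n)$ slabs, retired or not, in one ordered linked list, so the concatenation fits within the same bound.
\end{proof}

\section{Computing a Single Face}

\subsection{Overview and Formal Algorithm}

We may assume that $n$ is large. Write $\alpha=\alpha(n)$, and set
\[
r_0=\lceil n/\log^3n\rceil,\qquad d=\lceil\log^5n\rceil,\qquad q=\lceil\log^7n\rceil.
\]
Choose a random permutation of $S$, and choose $r$ uniformly from $\{r_0,\dots,2r_0-1\}$. Let $R$ consist of the first $r$ segments. The algorithm has three steps.

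\paragraph{Step 1: The sample face.}
Compute $\Phi(R)$ by Fact~\ref{fact:slowface}. Cut it into \emph{trapezoids} by extending vertical \emph{walls} through the face from its vertices and from $p$. There are $O(r\alpha)$ trapezoids, and each has $O(1)$ neighbors across walls.

Symbolically thicken the segments of $R$ by an infinitesimal amount, so that each boundary component of $\Phi(R)$ becomes a simple closed polygon. The components of the rest of the box are called \emph{pockets}. They are simple polygons, except that one is an annulus if $\Phi(R)$ does not reach the box. In that case, cut the annulus into two pockets by horizontal \emph{slits} from the leftmost and rightmost vertices of $\Phi(R)$ to the box. Add the trapezoid corners as vertices of the pockets. The top and bottom of a trapezoid are then each a single side of a pocket, or lie on the box.

Triangulate each pocket with more than $q$ vertices. By cutting the dual tree, which has maximum degree three, choose diagonals that divide it into polygons with at most $q$ vertices. We call these diagonals \emph{portals} and these polygons \emph{rooms}. A smaller pocket is a single room. There are $O(r\alpha/q)$ portals in total, and the rooms of each pocket form a tree.

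Preprocess every room and every pocket for ray shooting. Preprocess the subdivision into trapezoids and pockets for point location.

\paragraph{Step 2: Tracing.}
For each $f\in S\setminus R$, we find all trapezoids that $f$ meets. Cut $f$ at the slits into at most three pieces. For each piece, locate its left end and follow it to the right.

Inside $\Phi(R)$, we walk from one trapezoid to the next in constant time. When $f$ enters a pocket, we know the room it enters, and we shoot a ray in that room in $O(\log q)$ time. If the ray meets a portal before the piece ends, we repeat the shot in the whole pocket in $O(\log n)$ time. We also use the whole pocket when a piece starts inside one. Shots in a whole pocket are called \emph{expensive}.

\paragraph{Step 3: Local arrangements.}
Let $\Delta$ be a trapezoid met by $k_\Delta$ segments. Clip these segments to $\Delta$, add the top and bottom of $\Delta$, and compute the unbounded face of the result by Fact~\ref{fact:slowface}. Intersect that face with $\Delta$ by a plane sweep. This gives exactly those cells of $\Delta\setminus\bigcup S$ that touch a vertical side of $\Delta$. Glue two cells when they share an interval of a wall, and output the union of the cells reachable from $p$.

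The output is correct. The face $\Phi(S)$ is connected, lies in $\Phi(R)$, and contains the point $p$, which is on a wall. Hence each component of its intersection with a trapezoid touches a wall and is one of the computed cells.

\subsection{Two Sampling Bounds}

From now on, $f$ denotes the $(r+1)$st segment of the permutation, and $R'=R\cup\{f\}$. Given $R$, the segment $f$ is uniform in $S\setminus R$. Given $R'$, it is uniform in $R'$. The next two claims are standard~\cite{CS89,CEGSS93}, and we include their short proofs.

\begin{claim}\label{clm:destroy}
Let $D$ be the number of trapezoids of $\Phi(R)$ that are not trapezoids of $\Phi(R')$. Then $\E[D]=O(\alpha)$.
\end{claim}
\begin{proof}
Let $R_j$ consist of the first $j$ segments. A trapezoid of $\Phi(R_j)$ is determined by at most six segments. It is already a trapezoid of $\Phi(R_{j-1})$ unless the $j$th segment is one of these. Thus step $j$ creates $O(j\alpha)\cdot6/j=O(\alpha)$ trapezoids in expectation.

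A trapezoid destroyed in steps $r_0+1,\dots,2r_0$ was either present in $\Phi(R_{r_0})$ or created in those steps. The expected number destroyed is therefore $O(r_0\alpha)$. Averaging over the $r_0$ values of $r$ proves the claim.
\end{proof}

\begin{claim}\label{clm:net}
With probability $1-O(n^{-4})$, every trapezoid and every edge of $\Phi(R)$ has its interior crossed by $O((n/r)\log n)$ segments of $S$.
\end{claim}
\begin{proof}
There are $O(n^6)$ possible trapezoids and edges. One that is crossed by $k$ segments can occur only if $R$ avoids all of them, which has probability at most $(1-k/n)^r$. This is at most $n^{-10}$ when $k\ge10(n/r)\ln n$. Take a union bound.
\end{proof}

\subsection{Bounding Expensive Shots}

The points where $f$ crosses a boundary component of $\Phi(R)$ are called \emph{hits}. They cut that component into arcs, called \emph{gaps}. A \emph{mark} is an endpoint of a portal or slit that lies on the boundary of $\Phi(R)$, and a gap is \emph{marked} if it contains a mark. Let $G$ be the number of marked gaps over all components that $f$ hits.

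\begin{lemma}\label{lem:shots}
Tracing $f$ uses at most $G+O(1)$ expensive shots.
\end{lemma}
\begin{proof}
The first and last shots of the pieces of $f$ number $O(1)$. Every other expensive shot follows a \emph{chord}: a part of $f$ inside a pocket that joins two hits and crosses a portal.

Fix a boundary component with at least one chord. Form a graph whose nodes are the rooms that contain hits on this component, with one edge per chord. Each chord traces a nonempty path in a tree of rooms. Since $f$ is straight, it crosses each portal at most once, so these paths are simple and edge-disjoint. A tree has no nonempty closed walk without a repeated edge. The graph is therefore a forest, and there are fewer chords than rooms with hits. In particular, at least two rooms have hits.

Now walk once around the component from hit to hit. The room changes at least as many times as there are rooms with hits, and it can change only across a marked gap. So the component has more marked gaps than chords. Summing over components gives the lemma.
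\end{proof}

To bound $G$, we apply the record count to the boundary of $\Phi(R')$. Suppose $g\in R'$ appears on a boundary component. A \emph{long run} of $g$ is a maximal sequence of consecutive edges of that component that are not on $g$, provided it has more than $d$ edges.

\begin{lemma}\label{lem:runs}
The segments of $R'$ have $O(r)$ long runs in total.
\end{lemma}
\begin{proof}
Only components with more than $d$ edges matter, and we may assume there is one. Label their edges as in Fact~\ref{fact:ds}, concatenate their sequences, and cut each component into blocks of at most $d$ consecutive edges. This needs only $M=O(r\alpha/d)$ blocks. Different components share no symbol, so the concatenation has no subsequence $ababa$.

Each long run of $g$ is immediately preceded by an edge of $g$. Two such edges cannot lie in one block, since the block would then contain a long run. Hence the total number of long runs is at most the number $m$ of pairs (symbol, block containing it).

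Apply Lemma~\ref{lem:pairs} with $s=3$, taking the at most $4(r+1)$ symbols as objects and the blocks as leaves. A pair of bundles would give a subsequence $ababa$, so there is no pair. It follows that
\[
m\le16\left(4(r+1)+M\ell^4\right)=O\!\left(r+\frac{r\alpha\log^4n}{d}\right)=O(r).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gaps}
We have $\E[G]=O(1)$.
\end{lemma}
\begin{proof}
Call a gap \emph{long} if it contains more than $d$ whole edges, and \emph{short} otherwise. We bound the marked short gaps, and then all long gaps.

Fix $R$ satisfying Claim~\ref{clm:net}. A mark lies in a short gap only if $f$ crosses one of the $O(d)$ edges nearest to it along its component. This has probability $O(d\log n/r)$. There are $O(1+r\alpha/q)$ marks, so the expected number of marked short gaps is
\[
O\!\left(\frac{d\log n}{r}+\frac{\alpha d\log n}{q}\right)=o(1).
\]
Since $G=O(n\alpha)$ always, the samples that violate Claim~\ref{clm:net} also contribute $o(1)$.

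Now consider a long gap. The segment $f$ does not meet its interior, so a thin strip of $\Phi(R)$ along the gap lies in a single face of the arrangement of $R'$. There are two cases.

If that face is not $\Phi(R')$, then each whole edge of the gap bounds a trapezoid counted by $D$. A trapezoid is bounded by at most two edges. So there are at most $2D/d$ such gaps, which is $o(1)$ in expectation by Claim~\ref{clm:destroy}.

If that face is $\Phi(R')$, then the gap lies on its boundary, and the boundary turns onto $f$ at both ends of the gap. The gap is then a long run of $f$. Given $R'$, the segment $f$ is uniform among its $r+1$ segments. By Lemma~\ref{lem:runs}, it has $O(1)$ long runs in expectation.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:face}]
Step 1 takes $O(r\alpha\log^2n)=O(n)$ time.

Every trapezoid that $f$ meets is counted by $D$, and $f$ meets it in a single interval. Tracing $f$ therefore uses $O(1+D)$ walking steps and shots in rooms. By Lemma~\ref{lem:shots}, its total cost is
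\[
O\big((1+D)\log q+(1+G)\log n\big).
\]
By Claim~\ref{clm:destroy} and Lemma~\ref{lem:gaps}, this has expectation $O(\alpha\log\log n+\log n)=O(\log n)$. Given $R$, the segment $f$ is uniform in $S\setminus R$. Hence Step 2 takes $O(n\log n)$ expected time. The same reasoning gives $\E\left[\sum_\Delta k_\Delta\right]=O(n\alpha)$.

Step 3 spends $O\big((k_\Delta+1)\,\alpha\log^2(k_\Delta+2)\big)$ time on the trapezoid $\Delta$, including the sorting needed to glue cells along its walls. When Claim~\ref{clm:net} holds, every $k_\Delta$ is $O(\log^4n)$. This case contributes $O(n\alpha^2(\log\log n)^2)=o(n\log n)$ to the expected time. The other case has probability $O(n^{-4})$ and costs $O(n^3)$. The total expected time is $O(n\log n)$.
\end{proof}

\begin{thebibliography}{CEG+93}\small
\bibitem[AGR95]{AGR95} N. M. Amato, M. T. Goodrich, and E. A. Ramos. Computing faces in segment and simplex arrangements. In \emph{STOC}, 1995.
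\bibitem[ASS89]{ASS89} P. K. Agarwal, M. Sharir, and P. Shor. Sharp upper and lower bounds on the length of general Davenport--Schinzel sequences. \emph{J. Combin. Theory Ser. A}, 52, 1989.
\bibitem[Ata85]{Ata85} M. J. Atallah. Some dynamic computational geometry problems. \emph{Comput. Math. Appl.}, 11, 1985.
\bibitem[BDS95]{BDS95} M. de Berg, K. Dobrindt, and O. Schwarzkopf. On lazy randomized incremental construction. \emph{Discrete Comput. Geom.}, 14, 1995.
\bibitem[BFP+73]{BFPRT73} M. Blum, R. W. Floyd, V. Pratt, R. L. Rivest, and R. E. Tarjan. Time bounds for selection. \emph{J. Comput. Syst. Sci.}, 7, 1973.
\bibitem[CEG+93]{CEGSS93} B. Chazelle, H. Edelsbrunner, L. Guibas, M. Sharir, and J. Snoeyink. Computing a face in an arrangement of line segments and related problems. \emph{SIAM J. Comput.}, 22, 1993.
\bibitem[Cha96]{Cha96} T. M. Chan. Optimal output-sensitive convex hull algorithms in two and three dimensions. \emph{Discrete Comput. Geom.}, 16, 1996.
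\bibitem[Cha21]{Cha21} T. M. Chan. (Near-)linear-time randomized algorithms for row minima in Monge partial matrices and related problems. In \emph{SODA}, 2021.
\bibitem[CS89]{CS89} K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.}, 4, 1989.
\bibitem[DS65]{DS65} H. Davenport and A. Schinzel. A combinatorial problem connected with differential equations. \emph{Amer. J. Math.}, 87, 1965.
\bibitem[EGS90]{EGS90} H. Edelsbrunner, L. Guibas, and M. Sharir. The complexity and construction of many faces in arrangements of lines and of segments. \emph{Discrete Comput. Geom.}, 5, 1990.
\bibitem[GSS89]{GSS89} L. Guibas, M. Sharir, and S. Sifrony. On the general motion-planning problem with two degrees of freedom. \emph{Discrete Comput. Geom.}, 4, 1989.
\bibitem[Her89]{Her89} J. Hershberger. Finding the upper envelope of $n$ line segments in $O(n\log n)$ time. \emph{Inform. Process. Lett.}, 33, 1989.
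\bibitem[HS86]{HS86} S. Hart and M. Sharir. Nonlinearity of Davenport--Schinzel sequences and of generalized path compression schemes. \emph{Combinatorica}, 6, 1986.
\bibitem[HS95]{HS95} J. Hershberger and S. Suri. A pedestrian approach to ray shooting: Shoot a ray, take a walk. \emph{J. Algorithms}, 18, 1995.
\bibitem[HT84]{HT84} D. Harel and R. E. Tarjan. Fast algorithms for finding nearest common ancestors. \emph{SIAM J. Comput.}, 13, 1984.
\bibitem[Kir83]{Kir83} D. Kirkpatrick. Optimal search in planar subdivisions. \emph{SIAM J. Comput.}, 12, 1983.
\bibitem[KK90]{KK90} M. M. Klawe and D. J. Kleitman. An almost linear time algorithm for generalized matrix searching. \emph{SIAM J. Discrete Math.}, 3, 1990.
\bibitem[KPS26]{KPS26} S. Khanna, A. Putterman, and J. Song. A deterministic linear time algorithm for minimum spanning tree. arXiv preprint, November 2026.
\bibitem[KS86]{KS86} D. G. Kirkpatrick and R. Seidel. The ultimate planar convex hull algorithm? \emph{SIAM J. Comput.}, 15, 1986.
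\bibitem[Meg83]{Meg83} N. Megiddo. Linear-time algorithms for linear programming in $\R^3$ and related problems. \emph{SIAM J. Comput.}, 12, 1983.
\bibitem[Niv10]{Niv10} G. Nivasch. Improved bounds and new techniques for Davenport--Schinzel sequences and their generalizations. \emph{J. ACM}, 57, 2010.
\bibitem[NY98]{NY98} F. Nielsen and M. Yvinec. An output-sensitive convex hull algorithm for planar objects. \emph{Internat. J. Comput. Geom. Appl.}, 8, 1998.
\bibitem[Pet15]{Pet15} S. Pettie. Sharp bounds on Davenport--Schinzel sequences of every order. \emph{J. ACM}, 62, 2015.
\bibitem[SA95]{SA95} M. Sharir and P. K. Agarwal. \emph{Davenport--Schinzel Sequences and Their Geometric Applications}. Cambridge University Press, 1995.
\bibitem[Sze74]{Sze74} E. Szemer\'edi. On a problem of Davenport and Schinzel. \emph{Acta Arith.}, 25, 1974.
\bibitem[WS88]{WS88} A. Wiernik and M. Sharir. Planar realizations of nonlinear Davenport--Schinzel sequences by segments. \emph{Discrete Comput. Geom.}, 3, 1988.
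\end{thebibliography}

\end{document}
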